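\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.05in]{geometry}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\T{\mathbb{T}}
\def\E{\mathbb{E}}
\def\P{\mathbb{P}}
\def\PP{\mathcal{P}}
\def\e{\varepsilon}
\def\W{\widehat{W}}
\def\dir{\boldsymbol{\delta}}

\begin{document}

\title[Kinetic blocking in one dimension]{On the kinetic blocking of one-dimensional mean-field particle systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider $N$ particles on the circle with a smooth pair interaction of strength $1/N$, sampled independently from a homogeneous, linearly stable velocity profile. In higher dimensions collisions are expected to relax the profile on the Lenard--Balescu time scale $N$. It has been predicted since the 1960s that in one dimension nothing happens on this time scale. We prove this prediction near thermal equilibrium.

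Our first result is a deterministic inequality: up to boundary terms, the increment of the velocity distribution is cubic in a weak norm of the fluctuation. It holds because the two-body interaction symbol vanishes on its resonant set, and it is modeled on the quintic energy inequality of Deng, Ionescu and Pusateri for water waves.

Our second result combines this structure with propagation of randomness. A Penrose stable profile at distance $\lambda\in[N^{-1/2},1]$ from a Maxwellian persists for times $\lambda^{-1}N^{2/3-}$. This exceeds the Lenard--Balescu time when $\lambda\leq N^{-1/3-}$. In equilibrium even the $O(N^{-1/2})$ fluctuations of the velocity distribution are frozen up to time $N^{7/6-}$. For $\lambda=1$ we obtain the lifetime $N^{2/3-}$ without any monotonicity assumption, compared with the bound $N^{1/8}$ of Caglioti and Rousset.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
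\tableofcontents

\section{Introduction}

\subsection{Mean-field particle systems and the Vlasov equation}
Let $\T=\R/2\pi\Z$ and let $W(x)=\sum_{k\neq0}\W(k)e^{ikx}$ be a smooth, real, even potential. We study the Newton equations
\begin{equation}\label{newton}
\dot x_i=v_i,\qquad \dot v_i=-\frac1N\sum_{j=1}^NW'(x_i-x_j),\qquad z_i=(x_i,v_i)\in\T\times\R,\quad 1\leq i\leq N.
\end{equation}
Their flow $\Phi_t$ preserves Lebesgue measure and the Hamiltonian
\begin{equation}\label{ham}
H=\frac12\sum_iv_i^2+\frac1{2N}\sum_{i,j}W(x_i-x_j).
\end{equation}
The case $W(x)=-\cos x$ is the Hamiltonian mean-field (HMF) model \cite{AR}.

The empirical measure $\mu_t=N^{-1}\sum_i\dir_{z_i(t)}$ is a weak solution of the Vlasov equation. Every probability density $f(v)$, which we identify with the measure $f(v)\,dx\,dv/2\pi$, is a stationary solution of that equation. We consider profiles of the form
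\begin{equation}\label{profile}
f=Z^{-1}e^{-g_0},\qquad g_0(v)=\beta v^2/2+\lambda\psi(v),
\end{equation}
where $\beta>0$, $\psi$ is a real Schwartz function, and $\lambda\in[0,1]$ may depend on $N$. Such a profile can have any number of local maxima. We assume the stability condition of Penrose \cite{Pen}: for some $c_0>0$,
\begin{equation}\label{penrose}
|D_k(\zeta)|\geq c_0\quad\text{for all }k\neq0,\ \Im\zeta\neq0,\qquad D_k(\zeta):=1-\W(k)\int_\R\frac{f'(w)}{w-\zeta}\,dw.
\end{equation}
For $\lambda=0$ this is the classical condition that $1+\beta\W(k)>0$ for all $k$. In that case \eqref{penrose} also holds for all small $\lambda$. Constants in this paper may depend on $W,\beta,\psi,c_0$, but never on $N$ or $\lambda$.

We write $\xi[\varphi]=\int\varphi\,d\xi$ and $e_{k,\eta}(x,v)=e^{i(kx+\eta v)}$, and we measure distances in the weak norm
\begin{equation}\label{weak}
\|\xi\|_w:=\sup_{k\in\Z,\,\eta\in\R}\frac{|\xi[e_{k,\eta}]|}{1+|k|+|\eta|}.
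\end{equation}

\subsection{Motivation and main ideas}
Suppose that the particles are initially independent with law $f$. The classical theory of the mean-field limit \cite{BH,Dob} shows that $\mu_t$ stays close to $f$ for times of order $\log N$. This cannot be improved near unstable profiles \cite{HN}. Near stable profiles one observes long-lived \emph{quasi-stationary states}, which are eventually destroyed by collisions. The theory of Lenard and Balescu \cite{Len,Bal} predicts that this takes a time of order $N$.

In one dimension the Lenard--Balescu collision operator vanishes identically on homogeneous profiles. This observation goes back to Eldridge and Feix \cite{EF} and Dawson \cite{Daw}; see \cite{BD} for the HMF model. It leads to the prediction, known as \emph{kinetic blocking}, that relaxation takes much longer than $N$. Simulations give lifetimes between $N^{1.7}$ and $N^2$ \cite{Yam,RF}, and a formal kinetic equation on the time scale $N^2$ is derived in \cite{FBC}. We know of no proof of this effect for the system \eqref{newton}. The rigorous results that we are aware of, recalled in Subsection \ref{remarks2}, stop far short of the time $N$.

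Our starting point is the work of Deng, Ionescu and Pusateri \cite{DIP} on two-dimensional gravity waves, where the leading collision term is also absent. They show that the symmetrized interaction symbol vanishes on the resonant set and can be divided by the phase without loss. This gives an increment inequality of higher order than expected, controlled by a norm that is small for random data. We transfer this scheme to particles. It has two parts.

\smallskip
(1) \emph{Deterministic normal forms.} We correct the velocity distribution by a quadratic term, so that its time derivative becomes cubic in $\mu_t-f$. This holds along every trajectory.

\smallskip
(2) \emph{Propagation of randomness.} Applied to $g_0=-\log f+\mathrm{const}$, the same correction produces an almost invariant measure. Estimates for independent particles can then be used at all later times, and they give an additional gain in the cubic terms.

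\subsection{A cubic increment inequality}
Our first theorem involves no randomness.

\begin{theorem}\label{thm1}
Assume \eqref{profile}--\eqref{penrose} and let $g=g(v)$ be a real Schwartz function. Then every solution of \eqref{newton} satisfies, for all $t_1\leq t_2$,
\begin{equation}\label{cubic}
\big|\mu_{t_2}[g]-\mu_{t_1}[g]\big|\lesssim_g\|\mu_{t_1}-f\|_w^2+\|\mu_{t_2}-f\|_w^2+\int_{t_1}^{t_2}\|\mu_s-f\|_w^3\,ds.
\end{equation}
\end{theorem}

\subsubsection{Remarks}\label{remarks1}
We comment on the mechanism behind \eqref{cubic}.

\smallskip
(1) \emph{Two-body resonances.} The derivative of $\mu_t[g]$ is quadratic in $\mu_t-f$. After symmetrization its symbol is a multiple of $k(g'(v)-g'(w))$, while the phase is $k(v-w)$. The only resonances are the trivial ones, $v=w$, and the symbol vanishes there. In dimension $d\geq2$ the resonant set is the hyperplane $k\cdot(v-w)=0$, and the symbol does not vanish on it for general $g$.

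\smallskip
(2) \emph{Collective effects.} The linearized dynamics is not free transport, since each particle polarizes the background. The correction is therefore the difference quotient of a dressed function $h$ instead of $g'$. We find $h$ by solving a Volterra equation, and this is where \eqref{penrose} enters. Related conserved quadratic forms for the linearized Vlasov equation appear in \cite{MP}.

\smallskip
(3) \emph{Three-body resonances.} The cubic terms have phases $k_1v_1+k_2v_2+k_3v_3$ with $k_1+k_2+k_3=0$. These have nontrivial zeros, which drive the equation of \cite{FBC}. We therefore do not expect the power $3$ in \eqref{cubic} to be improvable.

\subsection{Long-term persistence of quasi-stationary states}
For random data one hopes that $\|\mu_t-f\|_w\approx N^{-1/2}$. Even granting this, \eqref{cubic} would keep $\mu_t[g]$ within $N^{-1/2}$ of its initial value only until time $N$. Our main theorem goes past this point.

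\begin{theorem}\label{thm2}
Assume \eqref{profile}--\eqref{penrose}. Let $\delta\in(0,1/10)$ and $M\geq1$, let $g$ be a real Schwartz function, and set
\begin{equation}\label{TN}
T_N:=N^{-\delta}\min\big(\lambda^{-1}N^{2/3},\,N^{7/6}\big).
\end{equation}
Assume that $z_1(0),\dots,z_N(0)$ are independent with law $f$. Then, with probability at least $1-C_{\delta,M,g}N^{-M}$, for all $|t|\leq T_N$ we have
\begin{align}
\|\mu_t-f\|_w&\leq N^{-1/2+\delta},\label{main1}\\
\big|\mu_t[g]-\mu_0[g]\big|&\leq N^\delta\big(N^{-1}+|t|N^{-5/3}\big).\label{main2}
\end{align}
\end{theorem}

\begin{corollary}\label{cor}
Assume either that $\W\geq0$ and $\beta>0$, or that $W(x)=-\cos x$ and $0<\beta<2$. Let the initial data have the Gibbs law, proportional to $e^{-\beta H}dz_1\cdots dz_N$. Then for $\delta,M,g$ as above, with probability at least $1-C_{\delta,M,g}N^{-M}$,
\begin{equation}\label{gibbs}
\sup_{|t|\leq N^{7/6-\delta}}\sqrt N\,\big|\mu_t[g]-\mu_0[g]\big|\leq2N^{-\delta/2}.
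\end{equation}
\end{corollary}

\subsubsection{Remarks and main ideas}\label{remarks2}
We discuss the meaning of these statements, earlier work, and the proof.

\smallskip
(1) \emph{Kinetic blocking.} Take $\psi\neq0$ and $\lambda=N^{-a}$ with $1/3<a<1/2$. Since $\psi$ is not a quadratic polynomial, $f$ is at distance of order $\lambda$ from the Maxwellian with the same momentum and energy. This is much larger than the statistical noise $N^{-1/2}$. For small $\delta$, \eqref{main1} shows that the deviation from equilibrium is still intact at time $N^{2/3+a-\delta}\gg N$. Corollary \ref{cor} says that the equilibrium fluctuations of the velocity distribution, which are of order one after multiplication by $\sqrt N$, do not evolve on the time scale $N$.

\smallskip
(2) \emph{Earlier results.} The closest work is that of Caglioti and Rousset \cite{CR1,CR2}. They proved lifetimes that are a small power of $N$, namely $N^{1/8}$ for the HMF model, for stationary states that are stable by the energy--Casimir method. Their framework is different and includes other models. For $\lambda=1$, Theorem \ref{thm2} gives $N^{2/3-\delta}$, assumes only linear stability, and keeps the error at the size of the noise up to a factor $N^\delta$. In general dimension, the Lenard--Balescu correction was justified for short times by Duerinckx \cite{Due}. Duerinckx and Saint-Raymond \cite{DSR} treated a linearized setting for times $N^r$ with $r$ small. See \cite{DL} for the kinetic time scale in a simplified model.

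\smallskip
(3) \emph{What is not proved.} We do not reach the predicted lifetime $N^2$. For profiles at a fixed distance from equilibrium we do not reach the time $N$. Our expansion of the cubic terms is limited to time windows shorter than $N^{1/3}$, and we exploit no cancellation between different windows. We note that $N^{1/3}$ is the Lyapunov time observed numerically in the homogeneous phase of the HMF model \cite{LRR}.

\smallskip
(4) \emph{The cubic terms.} Those containing a spatially homogeneous factor are removed by a second division. The others oscillate, and we gain a factor $\tau^{-1/2}$ by averaging them over a time $\tau=N^{1/3-}$. This plays the role of the Strichartz estimate in \cite{DIP}. The averaging is carried out by a regularized resolvent, in the spirit of \cite{KV}, expanded to high order. The terms of the expansion are estimated by a rank count, a familiar device in kinetic limits \cite{EY,LS}.

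\smallskip
(5) \emph{The almost invariant measure.} The corrected version of $\sum_ig_0(v_i)$ changes at the rate $\lambda N^{-2/3+}$. The measure defined by its exponential is therefore almost invariant up to time $T_N$, and the Penrose condition makes it comparable to the initial law. We conclude by a version of Bourgain's invariant measure argument \cite{Bou}. Measures built from modified energies were used in \cite{Tz}. Adiabatic invariants in probability were constructed for oscillator chains in \cite{CM,GMMP}.

\subsection{Organization}
Section \ref{prelim} sets up the fluctuation field and solves the linearized equation. Section \ref{normal} contains the two exact normal forms and the proof of Theorem \ref{thm1}. The remaining cubic terms are estimated in Section \ref{cubicsec}. In Section \ref{measure} we construct the almost invariant measure. Theorem \ref{thm2} and Corollary \ref{cor} are proved in Section \ref{final}.

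\section{Preliminaries}\label{prelim}

Throughout, $\P=f^{\otimes N}$, $\E$ is the corresponding expectation, and $\|\cdot\|_p$ is the norm of $L^p(\P)$. We let $\widehat f(\eta)=\int e^{i\eta v}f(v)\,dv$. Both $f$ and $\widehat f$ are bounded in the Schwartz class, uniformly in $\lambda$.

\subsection{The fluctuation field}
For a real signed measure $\xi$ on $\T\times\R$ with a finite first moment in $v$, let
\begin{equation}\label{XE}
X(k,\eta):=\xi[e_{k,\eta}],\qquad E_\xi(x):=-\int W'(x-y)\,\xi(dy\,dw)=\sum_{l\in\Z}il\W(l)X(l,0)e^{-ilx}.
\end{equation}
Functions of $\xi$ are regarded as functions of the particles by setting $\xi=\sqrt N(\mu-f)$. Let $L$ denote the derivative along the flow of \eqref{newton}. Then
\[
L\,\xi[\varphi]=\xi[v\partial_x\varphi]+f[E_\xi\partial_v\varphi]+N^{-1/2}\xi[E_\xi\partial_v\varphi].
\]
The first two terms add up to $\xi[A\varphi]$, where
\begin{equation}\label{defA}
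A\big(e^{ikx}a(v)\big)=ike^{ikx}A_ka,\qquad A_ka:=va-\W(k)\int_\R af'\,dv.
\end{equation}
Thus $L=L_0+N^{-1/2}L_1$, where $L_0$ and $L_1$ act on polynomials in $\xi$ by the Leibniz rule and
\begin{equation}\label{L01}
L_0\xi[\varphi]=\xi[A\varphi],\qquad L_1\xi[\varphi]=\xi[E_\xi\partial_v\varphi].
\end{equation}
In particular,
\begin{equation}\label{L1X}
L_0X(0,\eta)=0,\qquad L_1X(k,\eta)=-\eta\sum_{l\neq0}l\W(l)X(l,0)X(k-l,\eta).
\end{equation}

\begin{definition}\label{defP}
We write $F\in\PP_n$ if
\[
F=\int X(k_1,\eta_1)\cdots X(k_n,\eta_n)\,d\nu,
\]
where $\nu$ is a complex measure on $(\Z\times\R)^n$ and each moment of $|\nu|$ is bounded uniformly in $N$ and $\lambda$. We call the $k_j$ \emph{modes} and the $\eta_j$ \emph{frequencies}.
\end{definition}

By \eqref{L1X}, $L_1$ maps $\PP_n$ into $\PP_{n+1}$. The Marcinkiewicz--Zygmund inequality gives $\|\xi[v^je_{k,\eta}]\|_p\lesssim_{j,p}1$ for all $j\geq0$ and $p<\infty$. Hence
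\begin{equation}\label{static}
|F(\xi)|\lesssim\|\xi\|_w^n,\qquad\|F\|_p+\|LF\|_p\lesssim_p1,\qquad\text{for }F\in\PP_n,\ p<\infty.
\end{equation}

\subsection{The linearized flow}
We use the Volterra formulation of linear Landau damping, as in \cite{MV}. For functions of $\eta\in\R$ let $(a*b)(\eta)=\int_0^\eta a(\eta-s)b(s)\,ds$, with an oriented integral. This product is commutative and associative. Let $u_\eta(v)=e^{i\eta v}$, and define
\begin{equation}\label{defT}
[h](v,w):=\frac{h(v)-h(w)}{v-w},\qquad\mathcal Th(v):=\int_\R[h](v,w)f'(w)\,dw.
\end{equation}
We will use the identity
\begin{equation}\label{quot}
[u_\eta](v,w)=i\int_0^\eta e^{isv+i(\eta-s)w}\,ds.
\end{equation}

\begin{lemma}\label{volterra}
For $k\neq0$ let $K(s)=\W(k)s\widehat f(s)$.

(i) There is a continuous function $R$ on $\R$ such that $R+K*R=K$, $R(-s)=-\overline{R(s)}$, and $\|R\|_{L^1}\lesssim|\W(k)|$.

(ii) The function $h_\eta:=u_\eta-\int_0^\eta R(\eta-s)u_s\,ds$ satisfies $h_\eta+\W(k)\mathcal Th_\eta=u_\eta$.

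(iii) For every $k\in\Z$ there is a positive measure $m_k$ on $\R$, of mass $\lesssim1$, such that the equation $\partial_t\varphi=A\varphi$ with $\varphi(0)=e_{k,\eta}$ has a solution of the form
\begin{equation}\label{flow}
e^{tA}e_{k,\eta}=\int_\R\vartheta(k,\eta,t,y)\,e_{k,\eta+kt-y}\,m_k(dy).
\end{equation}
Here $\vartheta$ is a Borel function with $|\vartheta|\leq1$, which vanishes unless $|\eta+kt-y|\leq|\eta|+|kt|$.
\end{lemma}

\begin{proof}
(i) For $\Im\zeta<0$ we have
\[
\widetilde K(\zeta):=\int_0^\infty K(s)e^{-is\zeta}\,ds=-\W(k)\int_\R\frac{f(w)}{(w-\zeta)^2}\,dw=D_k(\zeta)-1.
\]
By \eqref{penrose}, the function $\widetilde K/(1+\widetilde K)$ lies in the Hardy space $H^2$ of the lower half-plane. It is therefore the transform of some $R\in L^2(0,\infty)$, which solves $R+K*R=K$ on $[0,\infty)$. On the real axis this transform and its derivative have $L^2$ norms $\lesssim|\W(k)|$. Thus $\|(1+s)R\|_{L^2}\lesssim|\W(k)|$, which gives the $L^1$ bound. Since $K(-s)=-\overline{K(s)}$, the stated extension solves the equation for $s<0$.

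(ii) The Fourier transform of $f'$ is $-is\widehat f(s)$, so \eqref{quot} gives $\W(k)\mathcal Tu_\eta=(K*u)(\eta)$. Hence
\[
(1+\W(k)\mathcal T)h=u+(K-R-R*K)*u=u.
\]
The same computation shows that $h+K*h=u$.

(iii) For $k=0$ take $m_0=\dir_0$. Let $k\neq0$. From $A_ku_\eta=vu_\eta+iK(\eta)$ we get
\[
iA_kh_\eta=ivh_\eta-(K-R*K)(\eta)=ivh_\eta-R(\eta)=\partial_\eta h_\eta.
\]
Since $u=h+K*h$, the required solution is
\[
e^{ikx}\Big(h_{\eta+kt}+\int_0^\eta K(y_1)h_{\eta+kt-y_1}\,dy_1\Big).
\]
Now insert $h_s=u_s-\int_0^sR(y_2)u_{s-y_2}\,dy_2$. This gives \eqref{flow}, with $m_k$ the usual convolution on $\R$ of $\dir_0+|K|dy$ and $\dir_0+|R|dy$. The support property holds because $y_1$ lies between $0$ and $\eta$, and $y_2$ lies between $0$ and $\eta+kt-y_1$.
\end{proof}

For $F$ as in Definition \ref{defP} we define $e^{tL_0}F$ by replacing each factor $\xi[e_{k,\eta}]$ with $\xi[e^{tA}e_{k,\eta}]$. Then $\partial_te^{tL_0}F=L_0e^{tL_0}F$.

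\section{Normal forms and proof of Theorem \ref{thm1}}\label{normal}

\subsection{Division at the trivial resonances}
For $k\geq1$ and $\eta\in\R$ define
\begin{equation}\label{defq}
q_{k,\eta}:=ik\W(k)\big\{X(k,0)X(-k,\eta)-X(-k,0)X(k,\eta)\big\}.
\end{equation}
This is the contribution of the modes $\pm k$ to $\xi[E_\xi u_\eta]$.

\begin{lemma}\label{division}
There is a measure $\nu_{k,\eta}$ on $[-|\eta|,|\eta|]^2$, symmetric in its two variables and of total variation $\lesssim|\W(k)||\eta|$, such that
\begin{equation}\label{defb}
b_{k,\eta}:=\int X(k,\eta_1)X(-k,\eta_2)\,\nu_{k,\eta}(d\eta_1d\eta_2)\qquad\text{satisfies}\qquad L_0b_{k,\eta}=-q_{k,\eta}.
\end{equation}
\end{lemma}

\begin{proof}
For a function $a(v,w)$ write $\langle a\rangle_k:=\iint e^{ik(x-y)}a(v,w)\,\xi(dx\,dv)\,\xi(dy\,dw)$. Then
\[
q_{k,\eta}=-ik\W(k)\big\langle u_\eta(v)-u_\eta(w)\big\rangle_k.
\]
By \eqref{defA} and the evenness of $\W$, we have $L_0\langle a\rangle_k=ik\langle(A_k\otimes1-1\otimes A_k)a\rangle_k$. Take $a=[h]$. Since $(v-w)[h]=h(v)-h(w)$ and $[h]$ is symmetric, we obtain
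\begin{equation}\label{homol}
L_0\langle[h]\rangle_k=ik\big\langle(h+\W(k)\mathcal Th)(v)-(h+\W(k)\mathcal Th)(w)\big\rangle_k.
\end{equation}
By Lemma \ref{volterra} (ii), $b_{k,\eta}:=\W(k)\langle[h_\eta]\rangle_k$ satisfies $L_0b_{k,\eta}=-q_{k,\eta}$. The representation and the bounds follow from \eqref{quot} and Lemma \ref{volterra} (i).
\end{proof}

\subsection{The two normal forms}
The next proposition removes the quadratic terms, and also all cubic terms that contain a zero mode.

\begin{proposition}\label{nf}
Let $g$ be a real Schwartz function. There are $B_g\in\PP_2$ and $C_g,J_g\in\PP_3$ such that
\begin{equation}\label{nf1}
L_0B_g=-\xi[E_\xi g'],\qquad L_1B_g+L_0C_g=J_g.
\end{equation}
The polynomial $B_g$ is real-valued and involves only modes $(k,-k)$ with $k\neq0$. The polynomial $J_g$ involves only modes satisfying
\begin{equation}\label{modes}
k_1+k_2+k_3=0,\qquad k_1k_2k_3\neq0.
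\end{equation}
\end{proposition}

\begin{proof}
\textbf{Step 1.} Write $g'=\int u_\eta\gamma(\eta)\,d\eta$ with $\gamma$ a Schwartz function. By \eqref{XE},
\[
\xi[E_\xi g']=\sum_{k\geq1}\int q_{k,\eta}\gamma(\eta)\,d\eta.
\]
We define $B_g:=\sum_{k\geq1}\int b_{k,\eta}\gamma(\eta)\,d\eta$. Since $\W$ and $\gamma$ decay rapidly, $B_g\in\PP_2$, and the first identity in \eqref{nf1} follows from Lemma \ref{division}. Since $h_{-\eta}=\overline{h_\eta}$, the function $\int h_\eta\gamma(\eta)\,d\eta$ is real. Its difference quotient is real and symmetric, so $B_g$ is real.

\textbf{Step 2.} By \eqref{L1X}, $L_1\{X(k,\eta_1)X(-k,\eta_2)\}$ is equal to
\[
-\sum_{l\neq0}l\W(l)X(l,0)\big\{\eta_1X(k-l,\eta_1)X(-k,\eta_2)+\eta_2X(k,\eta_1)X(-k-l,\eta_2)\big\}.
\]
All terms satisfy \eqref{modes}, except the first one when $l=k$ and the second one when $l=-k$. We collect the terms that satisfy \eqref{modes} into $J_g$. In the second exceptional term we exchange $\eta_1$ and $\eta_2$, which is allowed because $\nu_{k,\eta}$ is symmetric. The two exceptional terms then add up to
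\[
-k\W(k)\eta_1X(0,\eta_1)\big\{X(k,0)X(-k,\eta_2)-X(-k,0)X(k,\eta_2)\big\}=i\eta_1X(0,\eta_1)\,q_{k,\eta_2}.
\]
Since $L_0X(0,\eta_1)=0$, Lemma \ref{division} applies again. The second identity in \eqref{nf1} holds with
\[
C_g:=\sum_{k\geq1}\int\!\!\int i\eta_1X(0,\eta_1)\,b_{k,\eta_2}\,\nu_{k,\eta}(d\eta_1d\eta_2)\,\gamma(\eta)\,d\eta\in\PP_3.\qedhere
\]
\end{proof}

\subsection{Proof of Theorem \ref{thm1}}
We have $L_0\xi[g]=0$ and $L_1\xi[g]=\xi[E_\xi g']$. Therefore \eqref{nf1} gives
\begin{equation}\label{exact}
L\big(\sqrt N\,\xi[g]+B_g\big)=N^{-1/2}L_1B_g.
\end{equation}
Dividing by $N$ and using homogeneity, we find
\[
\frac d{dt}\big\{\mu_t[g]+B_g(\mu_t-f)\big\}=(L_1B_g)(\mu_t-f).
\]
Since $B_g\in\PP_2$ and $L_1B_g\in\PP_3$, the inequality \eqref{cubic} follows from \eqref{static}. \qed

\section{Estimates on the resonant cubic terms}\label{cubicsec}

The term $J_g$ cannot be removed by an exact division. In this section we remove it approximately. All estimates here concern independent particles at a fixed time.

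\begin{proposition}\label{resolvent}
Assume that $J\in\PP_3$ involves only modes satisfying \eqref{modes}. Let $\e\in(0,1/10)$ and $\tau=N^{1/3-\e}$. There is a polynomial $F$ in $\xi$, depending on $N$, such that for every $p<\infty$
\begin{equation}\label{res1}
\|F\|_p\lesssim_{\e,p}\tau^{1/2},\qquad\|J+LF\|_p\lesssim_{\e,p}\tau^{-1/2}.
\end{equation}
\end{proposition}

\subsection{Histories and the counting lemma}
A \emph{history of order} $n\geq1$ consists of integers $k_1,k_2,k_3$ satisfying \eqref{modes} and, for each $i\in\{2,\dots,n\}$, an integer $l_i\neq0$ and an index $a(i)\in\{1,\dots,i+1\}$. It describes a product of $n+2$ factors. The factors $1,2,3$ are the \emph{roots}, and the factor $i+2$ is a \emph{child} of the factor $a(i)$. For $s=(s_1,\dots,s_n)$ define
\begin{equation}\label{omega}
\omega_a(s):=-\sum_{i:\,a(i)=a}l_is_i+\begin{cases}k_as_1&\text{if }a\leq3,\\ l_{a-2}s_{a-2}&\text{if }a\geq4,\end{cases}\qquad\kappa_a:=\omega_a(1,\dots,1).
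\end{equation}
A root together with all its descendants is a \emph{family}. The modes $\kappa_a$ of the factors in the family of the root $r$ add up to $k_r$.

\begin{lemma}\label{count}
Fix a history of order $n$, a point $y\in\R^{n+2}$, and $\tau\in[1,N]$. Assume that $|w(s)|\leq\exp(-\sum_i|s_i|/(2n\tau))$. Then, for every $p<\infty$,
\begin{equation}\label{count1}
\Big\|\int_{\R^n}w(s)\prod_{a=1}^{n+2}X\big(\kappa_a,\omega_a(s)+y_a\big)\,ds\Big\|_p\lesssim_{n,p}\tau^{n/2}.
\end{equation}
The constant does not depend on the history or on $y$. If $n\geq2$, the same bound holds when we set $s_n=0$ and integrate only in $s_1,\dots,s_{n-1}$.
\end{lemma}

\begin{proof}
\textbf{Step 1: expansion of the moment.} We may assume that $p$ is even. Since $\overline{X(k,\eta)}=X(-k,-\eta)$, the $p$-th moment involves $p$ copies of the history, half of them with all signs reversed. There are $pn$ integration variables, which we still denote by $s$, and $p(n+2)$ factors, which we index by $\alpha$.

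Each factor has the form $N^{-1/2}\sum_i(e_\alpha(z_i)-f[e_\alpha])$, where $e_\alpha=e_{\kappa_\alpha,\omega_\alpha(s)+y_\alpha}$. We group the factors according to which particle indices coincide. By independence,
\[
\Big|\E\prod_\alpha X_\alpha\Big|\leq\sum_\pi N^{|\pi|-p(n+2)/2}\prod_{B\in\pi}\Big|f\Big[\prod_{\alpha\in B}(e_\alpha-f[e_\alpha])\Big]\Big|.
\]
Here $\pi$ runs over the partitions of the factors into blocks of size at least two, so $|\pi|\leq p(n+2)/2$.

We have $f[e_{k,\eta}]=\mathbf 1_{k=0}\widehat f(\eta)$. We expand the product over a block $B$ and use $|\widehat f(\eta)|\lesssim\langle\eta\rangle^{-2}$ and $\langle\eta+\eta'\rangle\lesssim\langle\eta\rangle\langle\eta'\rangle$. This shows that the contribution of $B$ vanishes unless $\sum_{\alpha\in B}\kappa_\alpha=0$, and that it is bounded by
\[
C\langle\ell_B(s)+y_B\rangle^{-2},\qquad\ell_B:=\sum_{\alpha\in B}\omega_\alpha,\quad y_B:=\sum_{\alpha\in B}y_\alpha.
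\]

Fix a partition $\pi$ all of whose blocks have total mode zero. Let $\rho$ be the rank of the linear forms $\ell_B$, $B\in\pi$. Choose $\rho$ forms and $\rho$ variables with a nonzero minor. This minor is an integer, so the integral of the chosen factors $\langle\ell_B+y_B\rangle^{-2}$ over the chosen variables is $O(1)$. Each of the other variables contributes $O(\tau)$. The contribution of $\pi$ is therefore at most
\begin{equation}\label{count2}
CN^{|\pi|-p(n+2)/2}\,\tau^{pn-\rho}.
\end{equation}
If $s_n=0$ in each copy, then the number of variables drops by $p$ and the rank drops by at most $p$. So \eqref{count2} holds in that case too.

We prove below that
\begin{equation}\label{rank}
\rho\geq|\pi|-p.
\end{equation}
Since $\tau\leq N$ and $|\pi|\leq p(n+2)/2$, it follows that \eqref{count2} is at most
\[
C\tau^{|\pi|-p(n+2)/2}\,\tau^{pn-|\pi|+p}=C\tau^{pn/2},
\]
which gives \eqref{count1}.

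\textbf{Step 2: reduction to clusters.} To prove \eqref{rank} we must show that the space of linear relations $\sum_Bc_B\ell_B=0$ has dimension at most $p$. Regard $c$ as a function on the factors that is constant on blocks. By \eqref{omega}, the coefficient of a variable $s_i$ with $i\geq2$ is $l_i(c_{i+2}-c_{a(i)})$. Hence $c$ is constant on each of the $3p$ families.

Join two families if some block meets both, and call the resulting connected components \emph{clusters}. Then $c$ is constant on clusters. The remaining conditions come from the variables $s_1$, one for each copy $j\in\{1,\dots,p\}$. They read
\[
\sum_{\mathcal C}c_{\mathcal C}\,\mathsf M_{\mathcal C,j}=0,
\]
where $\mathsf M_{\mathcal C,j}$ is the sum of the integers $k_r$ over the roots of copy $j$ that lie in the cluster $\mathcal C$. So the space of relations has dimension $n_c-\operatorname{rank}\mathsf M$, where $n_c$ is the number of clusters.

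\textbf{Step 3: counting clusters.} A cluster is a union of blocks, so its total mode is zero. By \eqref{modes} it cannot consist of a single family, or of exactly two families from the same copy.

Let $n_2$ be the number of clusters with exactly two families. Each of them joins two different copies $j,j'$, and its row of $\mathsf M$ is a nonzero multiple of $\mathbf e_j-\mathbf e_{j'}$. Let $p'$ be the number of copies that occur in this way. These rows are the edges of a graph on $p'$ vertices with no isolated vertex. The graph has at most $p'/2$ components, so $\operatorname{rank}\mathsf M\geq p'/2$.

Moreover $2n_2\leq3p'$, and every other cluster contains at least three families. Therefore
\[
n_c\leq n_2+\frac{3p-2n_2}3=p+\frac{n_2}3\leq p+\frac{p'}2\leq p+\operatorname{rank}\mathsf M.
\]
This proves \eqref{rank}.
\end{proof}

\subsection{Proof of Proposition \ref{resolvent}}
\textbf{Step 1.} Let $\mathcal R:=\int_0^\infty e^{-t/\tau}e^{tL_0}\,dt$, so that $(\tau^{-1}-L_0)\mathcal R$ is the identity. Define
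\[
F_1:=\mathcal RJ,\qquad F_{n+1}:=N^{-1/2}\mathcal RL_1F_n.
\]
By Lemma \ref{volterra} (iii), each $F_n$ is represented by a measure whose moments are finite for fixed $N$. Hence the integrals converge and may be differentiated. For $F:=F_1+\dots+F_{n_0}$ the sum telescopes, and
\begin{equation}\label{telescope}
J+LF=\tau^{-1}F+N^{-1/2}L_1F_{n_0}.
\end{equation}
We claim that
\begin{equation}\label{Fn}
\|F_n\|_p\lesssim_{n,p}\tau^{1/2}\big(N^{-1/2}\tau^{3/2}\big)^{n-1},\qquad N^{-1/2}\|L_1F_n\|_p\lesssim_{n,p}\tau^{1/2}\big(N^{-1/2}\tau^{3/2}\big)^{n}.
\end{equation}
Since $N^{-1/2}\tau^{3/2}=N^{-3\e/2}$, the bounds \eqref{res1} follow from \eqref{telescope} and \eqref{Fn} once $n_0\geq1/\e$.

\textbf{Step 2.} We prove \eqref{Fn}. The polynomial $F_n$ is obtained from $J$ by $n$ linear evolutions, of durations $t_1,\dots,t_n$, separated by $n-1$ applications of $L_1$. Let $s_i=t_i+\dots+t_n$.

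By \eqref{L1X}, the application of $L_1$ just before the $i$-th evolution has the following effect. It selects a factor $a(i)$ and lowers its mode by some $l_i\neq0$. It creates a new factor with mode $l_i$ and frequency $0$. Finally, it multiplies the product by $-l_i\W(l_i)$ and by the current frequency of the factor $a(i)$.

By \eqref{flow}, an evolution of duration $t$ adds $kt-y$ to the frequency of a factor of mode $k$. The shift $y$ is integrated against $\vartheta\,dm_k$, and the measure $m_k$ depends neither on the times nor on the frequencies.

It follows that the final factors are $X(\kappa_a,\omega_a(s)+y_a)$ as in \eqref{omega}. Here $y_a$ is the initial frequency of the factor minus the sum of its shifts. Let $\mathfrak h$ denote the list of all variables other than the times: the initial modes and frequencies, the $a(i)$, the $l_i$, and the shifts. Then
\[
F_n=N^{-(n-1)/2}\int d\mathfrak h\int_{\R^n}w_{\mathfrak h}(s)\prod_{a=1}^{n+2}X\big(\kappa_a,\omega_a(s)+y_a\big)\,ds.
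\]
The positive measure $d\mathfrak h$ is built from the total variation of the measure representing $J$, the weights $|l_i\W(l_i)|$, and the measures $m_k$. The function $w_{\mathfrak h}$ is supported where $0\leq s_n\leq\dots\leq s_1$. It contains the factor $e^{-s_1/\tau}$, the densities $\vartheta$, and the $n-1$ frequencies produced by $L_1$.

Let $\Lambda:=1+\sum_{a\leq3}(|k_a|+|\eta_a|)+\sum_i|l_i|$, where $\eta_a$ are the initial frequencies. By the support property of $\vartheta$, all frequencies that occur are bounded by $\Lambda(1+s_1)$. Hence
\[
|w_{\mathfrak h}(s)|\leq\Lambda^{n-1}(1+s_1)^{n-1}e^{-s_1/\tau}\lesssim_n\Lambda^{n-1}\tau^{n-1}\exp\Big(-\sum_i\frac{|s_i|}{2n\tau}\Big).
\]
Also $\int\Lambda^{n-1}d\mathfrak h\lesssim_n1$. Minkowski's inequality and Lemma \ref{count} now give
\[
\|F_n\|_p\lesssim N^{-(n-1)/2}\tau^{n-1}\tau^{n/2},
\]
which is the first bound in \eqref{Fn}. The polynomial $N^{-1/2}L_1F_n$ has the same representation as $F_{n+1}$, but with $s_{n+1}=0$ and no integration in that variable. The second bound therefore follows from the last statement of Lemma \ref{count}. \qed

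\subsection{The adiabatic invariants}
We now combine Propositions \ref{nf} and \ref{resolvent}.

\begin{proposition}\label{adiab}
Let $g$ be a real Schwartz function and $\e\in(0,1/10)$. There are observables $U_g$ and $\mathcal N_g$ such that
\begin{equation}\label{adiab1}
L\big(\sqrt N\,\xi[g]+B_g+U_g\big)=\mathcal N_g
\end{equation}
and, for every $p<\infty$,
\begin{equation}\label{adiab2}
\|U_g\|_p+\|LU_g\|_p\lesssim N^{-1/3},\qquad\|\mathcal N_g\|_p\lesssim N^{-2/3+\e}.
\end{equation}
\end{proposition}

\begin{proof}
Let $F$ be given by Proposition \ref{resolvent} with $J=J_g$, and set $U_g:=N^{-1/2}(C_g+F)$. By \eqref{exact} and \eqref{nf1}, the identity \eqref{adiab1} holds with
\[
\mathcal N_g:=N^{-1/2}(J_g+LF)+N^{-1}L_1C_g.
\]
The bounds on $U_g$ and $\mathcal N_g$ follow from \eqref{static} and \eqref{res1}. The bound on $LU_g$ follows from $LU_g=\mathcal N_g-N^{-1/2}L_1B_g$.
\end{proof}

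\section{The almost invariant measure}\label{measure}

Define
\begin{equation}\label{Theta}
\Gamma:=\beta\sum_{k\geq1}\W(k)X(k,0)X(-k,0)+\lambda B_\psi\in\PP_2,\qquad\Theta:=\sum_{i=1}^Ng_0(v_i)+\Gamma.
\end{equation}
The sum over $k$ is the potential energy in \eqref{ham}. Hence
\begin{equation}\label{Theta2}
\Theta=\beta H+\lambda\big(\sqrt N\,\xi[\psi]+B_\psi\big)+\mathrm{const},\qquad d\P=\mathrm{const}\cdot e^{-\Theta+\Gamma}\,dz_1\cdots dz_N.
\end{equation}
The measure $e^{-\Theta}dz_1\cdots dz_N$ is almost invariant as long as $\Theta$ is almost conserved. To compare it with $\P$ we need integrability of $e^{-\Gamma}$. This is not obvious, because $\Gamma$ is neither small nor positive.

\subsection{Coercivity}
For $h(v)=v$ we have $[h]=1$ and $\mathcal Th=0$. So \eqref{homol} and \eqref{nf1} give
\begin{equation}\label{L0Gamma}
L_0\Gamma=-\xi[E_\xi g_0'].
\end{equation}

\begin{lemma}\label{coercive}
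There is $c_1\in(0,1)$ such that, for every real $\chi\in L^2(f)$,
\[
\|\chi\|_{L^2(f)}^2+2\Gamma(\chi f)\geq c_1\|\chi\|_{L^2(f)}^2.
\]
\end{lemma}

\begin{proof}
In this proof $\|\cdot\|$ is the norm of $L^2(f)$. Let $\chi_t$ solve the linearized Vlasov equation
\[
\partial_t\chi_t+v\partial_x\chi_t=g_0'(v)E_{\chi_tf}(x),\qquad\chi_0=\chi.
\]
The right-hand side is a bounded linear operator on $L^2(f)$, so the equation generates a group. Since $f'=-g_0'f$, the measure $\xi_t=\chi_tf$ satisfies $\frac d{dt}\xi_t[\varphi]=\xi_t[A\varphi]$. Moreover $\frac d{dt}\|\chi_t\|^2=2\xi_t[E_{\xi_t}g_0']$. By \eqref{L0Gamma}, the quantity
\[
I:=\|\chi_t\|^2+2\Gamma(\xi_t)
\]
does not depend on $t$.

By duality, $\xi_t[e_{k,\eta}]=\xi_0[e^{tA}e_{k,\eta}]$. Formula \eqref{flow} shows that this is $O(\|\chi_0\|)$, uniformly in $k,\eta,t$. Thus $|\Gamma(\xi_t)|\lesssim\|\chi_0\|^2$, and the conservation of $I$ gives $\|\chi_t\|\leq C\|\chi_0\|$ for all $t\in\R$. Applying this bound backward in time, we get $\|\chi_t\|\geq C^{-1}\|\chi_0\|$.

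If $k\neq0$, then $\xi_t[e_{k,\eta}]\to0$ as $t\to\infty$, by \eqref{flow}, the Riemann--Lebesgue lemma and dominated convergence. Since $\Gamma$ involves only nonzero modes, $\Gamma(\xi_t)\to0$. Therefore $I=\lim_{t\to\infty}\|\chi_t\|^2\geq C^{-2}\|\chi_0\|^2$.
\end{proof}

\subsection{Exponential moments}
Write $2\Gamma=\int X(k,\eta_1)X(-k,\eta_2)\,d\nu$, where $\nu$ is carried by $\{k\neq0\}$. Regard $\mathcal K:=L^2(|\nu|)\oplus L^2(|\nu|)$ as a real Hilbert space. Define $\Upsilon(z)\in\mathcal K$ and $S\in\mathcal K$ by
\[
\Upsilon(z):=\big(e_{k,\eta_1}(z),\,e_{k,-\eta_2}(z)\big),\qquad S:=\xi[\Upsilon].
\]
Then $|\Upsilon(z)|\lesssim1$, $f[\Upsilon]=0$, and $|S|^2\in\PP_2$. The second component of $S$ is the conjugate of $X(-k,\eta_2)$, and $\Gamma$ is real. Hence
\begin{equation}\label{GammaS}
2\Gamma=\langle S,\mathcal BS\rangle
\end{equation}
for a symmetric operator $\mathcal B$ on $\mathcal K$ with $\|\mathcal B\|\leq1$.

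We use Bousquet's form of Talagrand's inequality \cite{Bsq}, in the following special case. Let $Y_1,\dots,Y_N$ be independent, identically distributed, centered vectors in a separable Hilbert space. Assume that $|Y_i|\leq b$ and that their covariance operator has norm at most $\varsigma^2$. Then $Z=|\sum_iY_i|$ satisfies, for all $x\geq0$,
\begin{equation}\label{bousquet}
\P\Big(Z\geq\E Z+\sqrt{2x(N\varsigma^2+2b\,\E Z)}+bx/3\Big)\leq e^{-x}.
\end{equation}

\begin{lemma}\label{expmom}
There is $q>1$ such that, for $N$ large,
\begin{equation}\label{exp1}
\E\big[e^{-q\Gamma}\mathbf 1_{\{|S|\leq N^{1/4}\}}\big]\lesssim1.
\end{equation}
Moreover, for every $M$ there is $C_M$ such that $\P(|S|^2>C_M\log N)\lesssim_MN^{-M}$.
\end{lemma}

\begin{proof}
Define $V:L^2(f)\to\mathcal K$ by $V\chi=f[\chi\Upsilon]$. Then $\Sigma:=VV^*$ is the covariance operator of $\Upsilon$, and $\|\Sigma\|\lesssim1$. Lemma \ref{coercive} says that $-V^*\mathcal BV\leq1-c_1$. By the polar decomposition of $V^*$, it follows that $-\Sigma^{1/2}\mathcal B\Sigma^{1/2}\leq1-c_1$.

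We have $\|(\Sigma+\theta)^{1/2}-\Sigma^{1/2}\|\leq\theta^{1/2}$. So there is a constant $\theta>0$ such that
\[
-(\Sigma+\theta)^{1/2}\mathcal B(\Sigma+\theta)^{1/2}\leq1-c_1/2.
\]
Equivalently, $-\mathcal B\leq Q:=(1-c_1/2)(\Sigma+\theta)^{-1}$. Let $|S|_*:=|Q^{1/2}S|$. Then
\[
|S|_*\approx|S|,\qquad-2\Gamma\leq|S|_*^2.
\]

We apply \eqref{bousquet} to $Y_i=Q^{1/2}\Upsilon(z_i)$. Here $b\lesssim1$, $\E Z\lesssim\sqrt N$, and we can take $\varsigma^2=1-c_1/2$. For some $c_2>0$ and all large $N$ we obtain
\[
\P\big(|S|_*\geq C+(1-c_2)\sqrt{2x}\big)\leq e^{-x}\qquad\text{for }0\leq x\leq N^{3/4}.
\]
Both claims follow; for \eqref{exp1} we may take any $q\in(1,(1-c_2)^{-2})$.
\end{proof}

\subsection{Propagation of randomness}
For an observable $Y$ we write $Y(t)=Y\circ\Phi_t$. Define the stopping time
\begin{equation}\label{stop}
\sigma:=\inf\big\{t\geq0:\ |S(t)|\geq N^{1/4}\ \text{ or }\ |\Theta(t)-\Theta(0)|\geq1\big\}.
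\end{equation}
Until time $\sigma$, moment bounds for independent particles remain valid up to a factor $N^\e$.

\begin{lemma}\label{transfer}
Let $\e>0$, $M\geq1$, and $a>0$. Let $Y$ be an observable that is $C^1$ along trajectories in case (i), and measurable in case (ii). Each of the following conclusions holds outside an event of probability $O(N^{-M})$, with a constant depending on $\e$, $M$ and the $C_p$.

(i) If $\|Y\|_p+\|LY\|_p\leq C_pa$ for all $p<\infty$, then $|Y(t)|\leq N^\e a$ for all $0\leq t\leq\min(\sigma,N^2)$.

(ii) If $\|Y\|_p\leq C_pa$ for all $p<\infty$, then $\int_0^t|Y(s)|\,ds\leq N^\e(1+t)a$ for all $0\leq t\leq\min(\sigma,N^2)$.
\end{lemma}

\begin{proof}
\textbf{Step 1.} We may assume that $N$ is large. Let $\Omega_0:=\{|S|^2\leq C_M\log N\}$, with $C_M$ as in Lemma \ref{expmom}. On $\Omega_0$ we have $\sigma>0$ and, by \eqref{GammaS}, $e^\Gamma\leq N^{C_M}$.

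Let $\varrho=\mathrm{const}\cdot e^{-\Theta+\Gamma}$ be the density of $\P$. If $\mathbf z\in\Omega_0$ and $t\leq\sigma(\mathbf z)$, then $|S(\Phi_t\mathbf z)|\leq N^{1/4}$ and $|\Theta(\Phi_t\mathbf z)-\Theta(\mathbf z)|\leq1$. Consequently
\[
\varrho(\mathbf z)\leq eN^{C_M}\,\big(\varrho\,e^{-\Gamma}\mathbf 1_{\{|S|\leq N^{1/4}\}}\big)(\Phi_t\mathbf z).
\]
We now use Liouville's theorem, H\"older's inequality and \eqref{exp1}. For every $G\geq0$ and $t\geq0$, with $q'=q/(q-1)$,
\begin{equation}\label{change}
\E\big[\mathbf 1_{\Omega_0}\mathbf 1_{\{t\leq\sigma\}}G(t)\big]\leq eN^{C_M}\,\E\big[G\,e^{-\Gamma}\mathbf 1_{\{|S|\leq N^{1/4}\}}\big]\lesssim N^{C_M}\|G\|_{q'}.
\end{equation}

\textbf{Step 2.} Let $\sigma'=\min(\sigma,N^2)$ and let $p$ be even. In case (i),
\[
\sup_{t\leq\sigma'}|Y(t)|^p\leq|Y(0)|^p+p\int_0^{\sigma'}|Y(s)|^{p-1}|LY(s)|\,ds.
\]
By \eqref{change}, the expectation of the right-hand side over $\Omega_0$ is $O_p(N^{C_M+2}a^p)$. The conclusion follows from Chebyshev's inequality once $p\e\geq C_M+2+M$.

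In case (ii), the same argument shows that $\int_0^{\sigma'}|Y(s)|^p\,ds\leq(N^\e a)^p$ outside an event of probability $O(N^{-M})$. We conclude by H\"older's inequality in time, since $t^{1-1/p}\leq1+t$.
\end{proof}

\section{Long-term persistence: proof of Theorem \ref{thm2}}\label{final}

\subsection{Proof of Theorem \ref{thm2}}
We treat $t\geq0$; negative times are handled in the same way. We may assume that $N$ is large. Let $\e=\delta/4$, and note that $T_N\leq N^2$.

\textbf{Step 1: an observable controlling the weak norm.} Let
\[
Y_w:=\sum_{k\in\Z}\int_\R\frac{|\xi[e_{k,\eta}]|^4+|\xi[ve_{k,\eta}]|^4}{(1+|k|+|\eta|)^4}\,d\eta.
\]
Since $\partial_\eta\xi[e_{k,\eta}]=i\xi[ve_{k,\eta}]$, the Sobolev embedding on unit intervals in $\eta$ gives $\|\xi\|_w^4\lesssim Y_w$. For $j\in\{0,1\}$ we have
\[
\|\xi[v^je_{k,\eta}]\|_p\lesssim_p1,\qquad\|L\xi[v^je_{k,\eta}]\|_p\lesssim_p1+|k|+|\eta|.
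\]
The function $(1+|k|+|\eta|)^{-3}$ is integrable on $\Z\times\R$, so $\|Y_w\|_p+\|LY_w\|_p\lesssim_p1$.

\textbf{Step 2: bounds up to the stopping time.} We apply Lemma \ref{transfer} (i) to $Y_w$, $|S|^2$, $B_g$, $U_g$, $U_\psi$, and Lemma \ref{transfer} (ii) to $\mathcal N_g$, $\mathcal N_\psi$. The hypotheses hold by Step 1, \eqref{static} and \eqref{adiab2}. Outside an event of probability $O(N^{-M})$, we obtain for all $t\leq\min(\sigma,T_N)$
\begin{equation}\label{good}
\begin{gathered}
Y_w(t)+|S(t)|^2+|B_g(t)|\lesssim N^\e,\qquad|U_g(t)|+|U_\psi(t)|\lesssim N^{-1/3+\e},\\
\int_0^t\big(|\mathcal N_g(s)|+|\mathcal N_\psi(s)|\big)\,ds\lesssim(1+t)N^{-2/3+2\e}.
\end{gathered}
\end{equation}
We work on this event from now on.

\textbf{Step 3: closing the bootstrap.} Since $H$ is conserved, \eqref{Theta2} and \eqref{adiab1} give $L(\Theta+\lambda U_\psi)=\lambda\mathcal N_\psi$. By \eqref{good} and \eqref{TN}, for $t\leq\min(\sigma,T_N)$,
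\[
|\Theta(t)-\Theta(0)|\lesssim\lambda N^{-1/3+\e}+\lambda(1+T_N)N^{-2/3+2\e}\lesssim N^{-\delta/2}.
\]
Also $|S(t)|\lesssim N^{\e/2}$. For large $N$ both bounds are strictly better than the thresholds in \eqref{stop}. By continuity $\sigma>T_N$, so \eqref{good} holds on all of $[0,T_N]$.

\textbf{Step 4: conclusion.} By Step 1 and \eqref{good},
\[
\|\mu_t-f\|_w=N^{-1/2}\|\xi(t)\|_w\lesssim N^{-1/2+\e/4},
\]
which implies \eqref{main1}. Next, $\sqrt N\,\xi[g]=N(\mu[g]-f[g])$. Integrating \eqref{adiab1} and using \eqref{good}, we get
\[
N\big|\mu_t[g]-\mu_0[g]\big|\lesssim N^\e+(1+t)N^{-2/3+2\e},
\]
which implies \eqref{main2}. \qed

\subsection{Proof of Corollary \ref{cor}}
Take $\lambda=0$. In both cases $1+\beta\W(k)>0$ for all $k$, so \eqref{penrose} holds. The Gibbs law has density $e^{-\Gamma}/\E e^{-\Gamma}$ with respect to $\P$. By Jensen's inequality, $\E e^{-\Gamma}\geq e^{-\E\Gamma}\gtrsim1$.

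If $\W\geq0$, then $\Gamma\geq0$ and the density is bounded.

If $W=-\cos x$, then $\Gamma=-\beta|X(1,0)|^2/2$. Choose $r>1$ with $r\beta<2$, and let $\mathsf g$ be a standard Gaussian vector in $\R^2\simeq\mathbb C$. We linearize the square by a Gaussian integral and use the bound $\frac1{2\pi}\int_\T e^{s\cos x}dx\leq e^{s^2/4}$. This gives
\[
\E e^{-r\Gamma}=\E_{\mathsf g}\E\,e^{\sqrt{r\beta}\,\mathsf g\cdot X(1,0)}\leq\E_{\mathsf g}e^{r\beta|\mathsf g|^2/4}=(1-r\beta/2)^{-1}.
\]

In both cases the density is bounded in $L^r(\P)$ for some $r>1$, uniformly in $N$. Since $M$ is arbitrary in Theorem \ref{thm2}, H\"older's inequality shows that the theorem remains true for the Gibbs law. We apply it with $\delta/2$ in place of $\delta$. For $|t|\leq N^{7/6-\delta}$, the bound \eqref{main2} gives
\[
\sqrt N\,\big|\mu_t[g]-\mu_0[g]\big|\leq N^{\delta/2}\big(N^{-1/2}+N^{-\delta}\big)\leq2N^{-\delta/2},
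\]
which is \eqref{gibbs}. \qed

\end{document}
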